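# Hamiltonian Floer theory for all closed symplectic orbifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct bulk-deformed Hamiltonian Floer cohomology, its product, the PSS ring isomorphism and spectral invariants for every closed symplectic orbifold. This was known for finite global quotients with rational symplectic class and special bulk classes. The rational Arnold conjecture for closed symplectic orbifolds follows. The proof uses a new definition of virtual counts, which needs neither Kuranishi structures nor gluing of sphere bubbles.

## 1. Introduction

Let $(Y,\omega)$ be a closed connected symplectic orbifold of dimension $2n>0$, with inertia orbifold $IY$. Fix a field $\mathbb K$ of characteristic zero. Let $\Lambda$ be the Novikov field of series $\sum a_iT^{b_i}$ with $a_i\in\mathbb K$ and real $b_i\to\infty$. Write $\operatorname{val}$ for its valuation and $\Lambda_{>0}$ for the elements of positive valuation.

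**Previous results.** For closed manifolds, Floer cohomology over $\mathbb Q$ is constructed in [FO, LT], and spectral invariants in [Sc, Oh, FOOO]. See [BX] for the integral theory. Chen and Ruan [CR1, CR2] defined the cohomology ring and the Gromov–Witten invariants of orbifolds. Orbifold Floer groups were studied for global quotients in [Mo] and for exact fillings in [GZ]. A Lagrangian theory is outlined in [COW].

The strongest Hamiltonian result for closed orbifolds known to me is due to Mak, Seyfaddini and Smith [MSS]. They construct Floer cohomology, its product, the PSS isomorphism and spectral invariants under three hypotheses:

1. $Y=[X/\Gamma]$ for a finite group $\Gamma$ acting faithfully on a closed manifold $X$;
2. $[\omega]$ is rational;
3. the bulk class is a combination of fundamental classes of nontrivial twisted sectors.

They note that their method can relax (3). Hypothesis (1) is basic to their construction, which uses $\Gamma$-covers of curves. We remove all three.

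**Theorem A.** *Let $Y$ be any closed symplectic orbifold as above, and let $\mathfrak b\in H^{\rm even}(IY;\Lambda_{>0})$.*

1. *Each nondegenerate $H\in C^\infty(S^1\times Y)$ has a $\mathbb Z/2$-graded Floer complex $CF(H;\mathfrak b)$ over $\Lambda$, freely generated by the good 1-periodic orbits. Its cohomology $HF(H;\mathfrak b)$ is independent of $H$, $J$ and all auxiliary choices, up to canonical isomorphism.*
2. *For nondegenerate $H,H',H''$ there are associative, supercommutative pair-of-pants products $HF(H;\mathfrak b)\otimes HF(H';\mathfrak b)\to HF(H'';\mathfrak b)$. This includes the case $H''=H\#H'$.*
3. *Counting genus zero orbifold stable maps gives a unital, associative, supercommutative product $*_{\mathfrak b}$ on $QH=H^*(IY;\Lambda)$, independent of choices. There are canonical isomorphisms $\mathrm{PSS}:QH\to HF(H;\mathfrak b)$ which intertwine the products.*

Good orbits are defined in §2. A *cap* of an orbit $x$ is a map $w$ from an orbifold disc with boundary $x$. Its action is $\mathcal A(x,w)=\int H_t(x)\,dt-\int w^*\omega$. For a subgroup $\Pi\subset\mathbb R$, let $\operatorname{Spec}_\Pi(H)$ be the set of these actions plus $\Pi$.

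**Theorem B.** *For $0\ne a\in QH$ there are spectral invariants $c^{\mathfrak b}(a,\cdot):C^\infty(S^1\times Y)\to\mathbb R$ with the following properties. Set $c^{\mathfrak b}(0,H)=-\infty$.*

1. *$c^{\mathfrak b}(a,0)=-\operatorname{val}(a)$.*
2. *$\int\min(H_t-H'_t)\,dt\le c^{\mathfrak b}(a,H)-c^{\mathfrak b}(a,H')\le\int\max(H_t-H'_t)\,dt$. In particular, monotonicity and the shift property hold.*
3. *Suppose $\Pi$ contains the areas of orbifold spheres and the exponents in $a$ and $\mathfrak b$. If $H$ is nondegenerate or $\Pi$ is discrete, then $c^{\mathfrak b}(a,H)\in\operatorname{Spec}_\Pi(H)$.*
4. *For mean-normalized $H$, the invariant depends only on the class of the flow in $\widetilde{\rm Ham}(Y)$.*
5. *$c^{\mathfrak b}(a*_{\mathfrak b}a',H\#H')\le c^{\mathfrak b}(a,H)+c^{\mathfrak b}(a',H')$.*
6. *$c^{\psi^*\mathfrak b}(\psi^*a,H\circ\psi)=c^{\mathfrak b}(a,H)$ for every symplectomorphism $\psi$.*

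**Corollary.** *A nondegenerate Hamiltonian on $Y$ has at least $\dim H^*(IY;\mathbb Q)$ isomorphism classes of 1-periodic orbits.*

For a weighted projective space $\mathbb P(w_0,\dots,w_n)$ the bound is $\sum w_i$, and generic rotations attain it. These orbifolds are not global quotients unless all $w_i=1$.

As in [MSS], the quantum product is defined by the same regularization as the Floer theory. We do not compare this regularization with other virtual classes.

**Method.** The energy distribution of a curve selects finitely many small discs in its domain, each with a lift to an orbifold chart. We call these *probes*, and we perturb the equation independently on each one. This gives transversality on every stratum and is automatically compatible with breaking. A formal expectation then turns the perturbed counts into rational numbers which multiply under breaking.

Multivalued perturbations and branched one-manifolds come from [FO, LT, Sa]. The use of transversality on each stratum to exclude bubbling is as in [CM]. The role of multiplicative counts is emphasized in [Ab].

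## 2. Classical input

Orbifolds are proper étale Lie groupoids up to equivalence, not necessarily effective. We write $|Y|$ for the coarse space. A map from a manifold to $Y$ is a morphism of stacks. Orbifold points of curves are treated as punctures.

For such a map $u$, the pullback $u^*TY$ is an ordinary vector bundle. Nearby maps are the maps $\exp_u\eta$, modulo $\operatorname{Aut}u$. On a connected domain, an automorphism is determined by its value at one point. A disc mapped into a chart $[V/\Gamma]$ has $|\Gamma|$ lifts to $V$, where a lift includes its identification with $u$.

Put $\iota_{X_H}\omega=-dH$. An *orbit* is a map $x:S^1\to Y$ with $\dot x=X_{H_t}(x)$. Call $H$ *admissible* if it is nondegenerate or zero. The orbits of $H=0$ form $IY$. If the angular coordinate is not fixed, such an orbit defines a point of the rigidified inertia orbifold $\bar IY$, which has charts $[V^g/(C(g)/\langle g\rangle)]$. Both orbifolds are closed and complex oriented, with the same coarse space.

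We use three standard facts [MS, Sa, FH, CR2]. All almost complex structures are compatible with $\omega$.

**(F1) Long cylinders.** For admissible $H$ there are $\hbar,\delta,C>0$, locally uniform in $J$, with the following property. A solution of Floer's equation on $[-R,R]\times S^1$ with energy $\epsilon^2<\hbar$ has the form $\exp_x\eta$ for $|s|\le R-1$, where $x$ is an orbit and
$$|\eta|+|\nabla\eta|\le C\epsilon\, e^{-2\delta(R-|s|)}.$$
Thus finite energy solutions converge exponentially at punctures, and nonstationary cylinders have energy at least $\hbar$.

**(F2) Compactness.** Solutions with bounded energy and boundedly many marked points subconverge to a stable broken curve with trees of spheres. Its components arise from finitely many sequences of rescalings or translations. Convergence is smooth away from special points, limits match at nodes, and no energy is lost.

**(F3) Linear theory.** Use $W^{1,4}$ sections with a small exponential weight, adding asymptotic constants tangent to $IY$ at punctures where $H=0$. Cauchy–Riemann operators are then Fredholm. Linear gluing preserves indices and determinant lines, provided asymptotic constants are matched at nodes.

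Consequently a nondegenerate orbit $x$ has a $\mathbb Z/2$-graded orientation line $o_x$. Determinant lines are canonically oriented relative to these lines, compatibly with gluing. Punctures with $H=0$ need no orientation line, since their asymptotic operators are complex linear. As in [CH, GZ, MSS], call $x$ *good* if $\operatorname{Aut}x$ preserves the orientation of $o_x$. All signs below are the usual ones determined by these identifications.

These facts require no global presentation of $Y$. Fact (F1) concerns sections of the ordinary bundle $x^*TY$; when $H=0$, a finite cover of each short loop lifts to a chart. Fact (F3) concerns ordinary bundles. The proof of (F2) uses only (F1), local elliptic estimates and the Arzelà–Ascoli theorem in charts; see [CR2, Theorem 2.3.8] for orbifold bubbling.

**Chains.** For an orbifold $Q$, consider the rational chain complex on isomorphism classes of smooth simplices in $Q$. On an open subset of a chart it is a complex of coinvariants, so it computes the rational homology of the coarse space. Subdivision and Mayer–Vietoris give the same conclusion for open subsets of a compact orbifold.

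If $Q$ is closed and oriented, a fundamental cycle $z_Q$ pulls back to a locally finite cycle in each chart. We normalize it to have local degree one there.

## 3. A formal expectation

Choose smooth functions $f_j$, compactly supported in the open unit disc and with values in $\mathbb R^{2n}$, whose span is dense in $L^4$ of the disc. Scale them so that $\|f_j\|_{C^j}\le1$. Let $\mathcal E=\ell^1$, and regard $e\in\mathcal E$ as the function $\sum e^jf_j$. This assignment is bounded in every $C^k$ norm.

A property holds *generically* on $\mathcal E^N$ if it holds on a comeagre subset of some neighbourhood of $0$. By Baire's theorem, the constant function $1$ does not vanish generically. So there is a $\mathbb Q$-linear functional $L$ on all functions $\mathcal E\to\mathbb Q$ which kills the generically vanishing ones and has $L(1)=1$.

Write $L_i$ for $L$ applied in the $i$-th variable. For $f:\mathcal E^N\to\mathbb Q$ put
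$$\mathbb Ef=\frac1{N!}\sum_{\pi\in S_N}L_{\pi(1)}\cdots L_{\pi(N)}f .$$

**Lemma 1.** *The functional $\mathbb E$ is linear, is invariant under permuting variables, and kills generically vanishing functions. Moreover $\mathbb E1=1$, and $\mathbb E(fg)=\mathbb Ef\cdot\mathbb Eg$ when $f$ and $g$ depend on disjoint sets of variables.*

*Proof.* By the Kuratowski–Ulam theorem [Ke, 8.41], a comeagre subset of a product has comeagre slices over a comeagre set. So each $L_i$ preserves generic vanishing.

For a fixed order of the variables, linearity shows that the iterated functional of $fg$ is the product of those of $f$ and $g$ in the induced orders. Every pair of induced orders occurs equally often. The other statements are immediate. ∎

In particular, $\mathbb Ef$ makes sense for a function defined only generically. No boundedness or measurability is needed.

## 4. Surfaces and configurations

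Identify $\mathbb R\times S^1$ with $\mathbb C^*$ by $z=e^{2\pi(s+it)}$. A *surface with $r\ge0$ inputs* is $S=\mathbb C\setminus\{p_1,\dots,p_r\}$ with disjoint ends
$$z=p_i+a_ie^{2\pi(s+it)},\qquad a_i>0.$$
Here $s\le0$ on the inputs $i\ge1$, and $s\ge0$ on the output $i=0$.

A surface carries a Hamiltonian-valued one-form $K$, almost complex structures $J_z$, and a smooth function $\theta>3$. On each end, $K=H_t\,dt$ with $H$ admissible, and $J,\theta$ are constant. By (F1), we can and do require that nonconstant $J_z$-holomorphic cylinders have energy greater than $3/\theta(z)$. On the ends we require the same of nonstationary Floer cylinders.

Put $\bar\partial_Ku=(du-X_K)^{0,1}$ and $E(u)=\int(u^*\omega-d(K(u)))$. Then
$$\tfrac12\int|du-X_K|^2=E(u)+\int\mathcal R_K(u)+\int|\bar\partial_Ku|^2. \tag{1}$$
The curvature $\mathcal R_K$ vanishes on the ends. For $K=H_{s,t}\,dt$ it equals $\partial_sH\,ds\wedge dt$.

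We allow disjoint unions, and smooth families $S_\lambda$ with $\lambda\in I$, where $I$ is a point, $[0,1]$ or $[0,\infty]$. Data on nondegenerate ends are independent of $\lambda$. Data on *zero ends*, where $H=0$, may vary. If $I=[0,\infty]$, then $S_\infty$ consists of two surfaces, with the output of one matched to an input of the other. For large $\lambda$, the surface $S_\lambda$ is their gluing along a neck of length $2\lambda$. Gluing is affine, so every surface has a well-defined affine structure.

A *configuration* has components of three kinds.

| Component | Domain | Reparametrization group $G$ |
|---|---|---|
| principal | a connected piece of $S_\lambda$ | trivial |
| cylinder | $\mathbb C^*$ | $\mathbb R_{>0}$ if $H$ is nondegenerate, $\mathbb C^*$ if $H=0$ |
| sphere | $\mathbb C$, with root $\infty$ | the complex affine group |

Chains of cylinders lie at the ends and at the broken neck. Trees of spheres are attached by their roots, and use the $J$ and $\theta$ of their attaching point. We also consider chains of cylinders and rooted trees on their own.

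There are finitely many ordered marked points. The *special points* of a component are its marked points and the points where further spheres are attached. Each component carries a map to $Y$, defined away from its special points and lying in the space of (F3). Limits match at the nodes. All loops run counterclockwise in the affine coordinate, so matching means isomorphism of orbits. The topological energy $E$ is summed over components.

The *mass measure* is $\theta$ times the sum of the energy density and unit atoms at the marked points. For a component $C$, restrict this measure to $C$ and the trees attached at its special points. Push it forward to $C\times|Y|$, collapsing the trees in the first factor and applying the map in the second. Call the result $m_C$.

We require *stability*: a sphere with fewer than two special points, or a cylinder with none, has mass greater than $1$ away from its special points. Consequently $m_C$ has mass greater than $1$ over every special point, and a bound on total mass bounds the number of components. For unperturbed solutions this is the usual stability condition, and the masses just mentioned exceed $3$.

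## 5. Probes

### Types

A *type* is modelled on one of the three kinds of component, with group $G$. It specifies:

- a relatively compact open *window* $\Omega$ in the model domain;
- a round disc $B$ with $4\bar B\subset\Omega$;
- a chart $[V/\Gamma]$ of $Y$, with $V\subset\mathbb R^{2n}$;
- functions $\sigma$ and $\chi$, described below.

We scale charts so that the Euclidean metric dominates a fixed metric on $Y$.

A *frame* is an embedding $\phi$ of $\bar\Omega$ into a component $C$. For sphere types it may be any affine embedding into any component. For cylinder types it is a map $z\mapsto gz$, $g\in G$, into a cylinder, end or neck. For principal types it is the inclusion.

A frame gives a measure $m=\phi^*m_C$ and a map $v=u\circ\phi$. The *observables* are the numbers
$$\int\psi\,dm,\qquad \int\psi(z,v(z))\,d^2z,\qquad \int\psi(z,v(z))\,|dv|^4\,d^2z ,$$
where $\psi\in C_c^\infty(\Omega\times Y)$. In the last two kinds, $\psi$ is supported over $3B$. Derivatives along $G$ of observables of the first kind are again of that kind.

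The function $\sigma$ is an affine function of finitely many observables of the first kind, with values in $\mathbb R^{\dim G}$. The function $\chi$ is a smooth, compactly supported, $[0,1]$-valued function of finitely many observables. We require the following on $\operatorname{supp}\chi$.

- **(T1)** The derivative of $\sigma$ along $G$ has determinant bounded away from zero.
- **(T2)** For a cylinder type, $m$ has mass at least $2$. For a sphere type, there is a fixed $r_0>0$ such that $m$ has mass at least $2$ outside every disc of radius $r_0$.
- **(T3)** The mass over $4B$ is at most $1$. The integral $\int_{2B}|dv|^4$ is bounded, and $v(2B)$ lies in a fixed compact subset of the chart.

Conditions (T1), (T2) and the first part of (T3) must be enforced by observables of the first kind alone. In particular, $4B$ contains no special point whenever the other observables are used.

### Systems

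A *system* is a countable collection of types $\tau$, each with a smooth weight $\rho_\tau(\lambda,\phi)\in[0,1]$. We require that, for each $M$, only finitely many types allow mass at most $M$ on $\operatorname{supp}\chi$. The weights obey the following rules.

- They vanish before the window leaves the region in which frames are allowed.
- For a sphere type, the weight is a function of $\lambda$ and the position of the frame, times a cutoff in its size. Size is measured in a metric which is cylindrical on ends and necks. The cutoff equals $1$ for small frames and vanishes for large ones. On a sphere, the weight is the first factor evaluated at the point where its tree is attached.
- On cylinders the weights are invariant under reparametrization. Far out on an end they agree with the weights on that end's cylinders. In a gluing family, for large $\lambda$ they are obtained by gluing those of $S_\infty$. Here “far” and “large” may depend on the type.

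A *probe* of a configuration $\xi$ is a triple $p=(\tau,\phi,\tilde v)$ such that $\sigma=0$, the observables lie in $\operatorname{supp}\chi$, the frame lies in $\operatorname{supp}\rho_\tau$, and $\tilde v$ is a lift of $v|_{2B}$ to $V$. Let $\mathcal P(\xi)$ be the set of probes. Put $\chi_p=\rho_\tau\chi$, and call $p$ *active* if $\chi_p>0$.

Identify $B$ with the unit disc. Then $e\in\mathcal E$ is a section of $\tilde v^*TV$, and we put
$$\nu_p(e)=\phi_*\big((e\,d\operatorname{Re}z)^{0,1}\big).$$
This is a $(0,1)$-form with values in $u^*TY$, supported in $\phi(\bar B)$. The construction is invariant under all isomorphisms of configurations.

**Lemma 2.**

*(a) The number of probes is bounded on configurations of mass at most $M$.*

*(b) Let $\xi_j$ converge to a stable configuration $\xi$, either as in (F2) or in the Sobolev topology. Each probe $p$ of $\xi$ has a unique nearby continuation $p_j$ with $\sigma=0$, and $\chi_{p_j}\to\chi_p$. For large $j$, every probe of $\xi_j$ is such a continuation.*

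*(c) Within a fixed combinatorial type, the continued frames, $\chi_p$ and $\nu_p(e)$ depend smoothly on the configuration.*

*Proof.* (a) There are boundedly many types, components and lifts, so fix a type and a component. The second derivatives of $\sigma$ along $G$ are bounded in terms of $M$. By (T1), the frames of probes are therefore uniformly separated in $G$.

For a cylinder type, each point then lies in boundedly many windows. Each window has mass at least $2$, which gives the bound.

For a sphere type, consider the pairs of points in the window at distance at least $r_0$ in the frame's coordinate. By (T2), this set has $m_C\otimes m_C$-measure at least $4$. The frames whose sets contain a given pair lie in a translate of a fixed compact subset of $G$. So each pair is used boundedly often, and there are $O(M^2)$ frames.

(b) No mass is lost in the limit. Hence observables of the first kind converge along convergent frames. Condition (T1) and the implicit function theorem give the continuation. By (T3), the maps converge near $3\bar B$, so the other observables and the lifts converge too. The weights converge by their definition.

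Conversely, take a sequence of probes of one type whose frames do not subconverge to a frame of a component of $\xi$. For a cylinder type, the pulled-back measures tend to zero. For a sphere type, a subsequence tends to a measure supported over at most one point, since the frames degenerate into a neck or a point of $\xi$. Both possibilities contradict (T2). So the frames subconverge. The limit is a probe because the defining conditions are closed.

(c) After a change of variables, the frame enters an observable only through smooth coefficients. Observables are therefore jointly smooth in the frame, the $W^{1,4}$ map and the positions of special points. Apply the implicit function theorem. ∎

Call a system *complete* if every component of every unperturbed solution, including every rooted tree, carries an active probe. A *Floer datum* $\mathbf H$ is a triple $(H,J,\theta)$ with a complete system on its cylinders and trees.

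**Lemma 3.** *Every system can be enlarged to a complete one. No change is needed on the cylinders of an end, or at an endpoint of $I$, where it is already complete.*

*Proof.* We first construct a type with an active probe on a given component $C$ of an unperturbed solution. If $C$ is a cylinder, $m_C$ has mass greater than $3$. If $C$ is a sphere, $m_C$ has mass greater than $3$ outside each point. Indeed, either there are two special points, or the map is a nonconstant holomorphic plane or cylinder.

We claim that no one-parameter subgroup of $G$ preserves $m_C$. Since $m_C$ is finite and has the properties just stated, such a subgroup would consist of rotations. There would be no special points away from the centre, so the map would be nonconstant and holomorphic. Away from the centre, its graph is the support of $m_C$. The map to $|Y|$ would then be constant on circles. Its local lifts would be too, which is impossible.

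Hence there are $\dim G$ observables of the first kind whose derivative along $G$ is invertible at $m_C$. Subtract their values to define $\sigma$. Take $\Omega$ large and $B$ small, away from special points.

Conditions (T1)–(T3) now follow from finitely many strict inequalities on observables which hold for $C$. For (T2), cover $\bar\Omega$ by finitely many small discs and use test functions vanishing near each disc. For the chart condition, use Morrey's inequality
$$\operatorname{osc}_{2B}v\le C\Big(\operatorname{area}(B)\int_{2B}|dv|^4\Big)^{1/4}$$
together with an observable forcing $v(B)$ to meet a small ball in the chart. Let $\chi$ be a bump function supported where these inequalities hold. If $m_C$ has mass greater than $M-1$, we also impose that inequality. Choose a weight which is positive at $C$.

Now induct on $M$, supposing that all components with $m_C$ of mass at most $M-1$ have active probes. For each remaining component of mass at most $M$, construct a type as above. Having an active probe is an open condition, and the strata are second countable. So countably many of these types $\tau_1,\tau_2,\dots$ suffice.

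In fact finitely many suffice. Otherwise, choose components $C_j$ of mass at most $M$ with no active probe of an old type or of $\tau_1,\dots,\tau_j$. By (F2), the $C_j$ with their trees subconverge. A limit component arising from $C_j$ has mass at most $M$, so it has an active probe of an old type or of some $\tau_i$. This contradicts Lemma 2(b).

The types added at stage $M$ require mass greater than $M-1$, so their union is a system. Apply the argument first to the cylinders and trees of the ends, and then to the surfaces. New weights are needed only near places where completeness fails. This gives the relative statement. ∎

From now on all systems are complete, and every end carries a Floer datum. By Lemma 3, any two surfaces with the same Floer data on corresponding ends are joined by a family. Gluing families exist for the same reason.

## 6. The perturbed equation

A *problem* $\mathsf M$ consists of:

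- a family of surfaces, or the cylinders of a nondegenerate Floer datum;
- an orbit at each nondegenerate end;
- a number $k$ of marked points;
- a smooth constraint $\gamma:\Sigma\to(IY)^h\times(\bar IY)^k$, where $h$ is the number of zero ends and $\Sigma$ is an oriented product of simplices;
- a topological energy $E$ and a dimension $d$.

Its configurations include a point $q\in\Sigma$ and isomorphisms of their limits with the given orbits and with $\gamma(q)$. The isomorphism at the output ensures that unbroken configurations have no automorphisms.

The *codimension* of a configuration is the codimension of the face of $I\times\Sigma$ containing $(\lambda,q)$, plus $2$ for each sphere or zero cylinder, plus $1$ for each nondegenerate cylinder. Subtract $1$ for a cylinder problem. We require that the Fredholm index on the configuration's stratum, minus the dimension of its reparametrization group, equal $d$ minus the codimension. By (F3), this requirement passes to limits.

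Fix $\mathbf e=(e_1,\dots,e_N)\in\mathcal E^N$. A *labelled solution* is a configuration $\xi$ with an injection $l:\mathcal P(\xi)\to\{1,\dots,N\}$ such that
$$\bar\partial_Ku=\sum_{p\in\mathcal P(\xi)}\chi_p\,\nu_p(e_{l(p)}). \tag{2}$$
On spheres $K=0$.

The right side has $L^2$ norm at most $C\sum\|e_i\|$. When this is at most $1$, identity (1) bounds the mass by a number $M$ depending only on the problem. We take $N$ at least as large as the bound in Lemma 2(a).

By Lemma 2, a labelling of $\mathcal P(\xi)$ defines equation (2) for all nearby configurations. We call this local equation a *branch*.

**Lemma 4 (Compactness).** *Labelled solutions with small $\mathbf e_j\to\mathbf e$ subconverge to a labelled solution for $\mathbf e$. If $\mathbf e$ is sufficiently small, every component of every labelled solution carries an active probe.*

*Proof.* Pass to a subsequence with constant combinatorial type, probe types and labels.

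Consider one sequence of probes, and work in its coordinate. No other probe whose disc meets $3B$ can have relative size tending to zero. Such a probe would be of sphere type, and its window would eventually lie in $4B$, contradicting (T2) and (T3). Hence all terms of (2) have coefficients bounded in $C^\infty$ on $2B$, as functions of the point and the lift. The $W^{1,4}$ bound in (T3) and elliptic regularity give smooth subconvergence of the lifts on $\frac32B$.

Outside the probe discs the equation is unperturbed. Run the proof of (F2), starting its selection of rescalings with the frames of the probes. No energy concentrates near their discs. All further bubbles and all necks therefore lie where the equation is unperturbed, and that proof applies there without change.

Discard the unperturbed limit components that are constant or stationary and unstable. A component carrying a limit of frames is stable by (T2). Thus the limit is stable, and Lemma 2(b) shows that it satisfies (2). Any additional probes of the limit are inactive, and receive unused labels.

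If the last statement failed, we could take counterexamples with $\mathbf e_j\to0$. Their limit is unperturbed, so completeness and Lemma 2(b) give a contradiction. ∎

**Lemma 5 (Transversality).** *Generically in $\mathbf e$, every branch is transverse on every stratum, including its matching conditions and constraints. In particular, there are no solutions of codimension greater than $d$.*

*Proof.* At a solution, linearize (2) in $\mathbf e$ and in variations of the maps which vanish asymptotically at all punctures. We claim that this operator is surjective. Its range is closed, since the derivative in the maps is a compact perturbation of a Cauchy–Riemann operator.

Let $\alpha$ annihilate the range. Distinct probes have distinct labels, so we can vary their perturbations independently. By density of $\mathcal E$, the form $\alpha$ vanishes on the disc of every active probe.

The derivative in the maps of an active probe's term is supported in its closed disc. The derivative of an inactive probe's term is zero, because $\chi_p\ge0$ has a minimum there. So $\alpha$ annihilates all these derivatives. It therefore solves the adjoint of the ordinary linearized Cauchy–Riemann equation on each component.

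By Lemma 4, $\alpha$ vanishes on an open subset of every component. Unique continuation gives $\alpha=0$, proving the claim.

It follows that the asymptotic values can be prescribed freely to first order. The matching conditions and constraints are thus universally transverse. Apply the Sard–Smale theorem to a countable cover by branches.

Finally, the reparametrization group acts locally freely on solutions, because it moves the frames. So a nonempty stratum has index at least the dimension of this group. ∎

If $d=0$, Lemmas 4 and 5 show that there are generically finitely many labelled solutions, all of codimension zero. If $d=1$, there are no spheres or zero cylinders. The only degenerations are a single breaking at a nondegenerate orbit, or a broken zero neck at $\lambda=\infty$. A broken solution includes the isomorphism between its two limits at the break.

**Lemma 6 (Gluing).** *Let $d=1$, let $\mathbf e$ be generic, and let $(\zeta,l)$ be a broken solution. The unbroken solutions of the branch $l$ near $\zeta$ form one arc, parametrized by large neck length and converging to $\zeta$.*

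*Proof.* On each cylinder piece, fix the translation by prescribing the $s$-coordinate of the centre of one active probe. These normalizations, or the parameter $\lambda$, define the neck length $2R$. For fixed $R$ we obtain a Fredholm equation $F_R=0$ of index zero. By Lemma 5, the broken equation has invertible linearization $D_\infty$ at $\zeta$.

By Lemma 2(b), all nearby probes continue those of the two pieces. Their windows stay a bounded distance into the ends. We start the neck beyond these windows. The perturbations and normalizations are then fixed smooth functions of the data off the neck, and the equation on the neck is unperturbed.

On the neck $[-R,R]\times S^1$, write maps as sections $\eta$ along the orbit $x$, using a linear chart if $H=0$. The linearization at $x$ is $\partial_s+A$, where $A$ is self-adjoint and $\ker A$ is $0$ or $T_xIY$. Small elements of $\ker A$ are exact solutions. Let $\eta^0$ be the projection of $\eta(0,\cdot)$ to $\ker A$. Use the norm
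$$|\eta^0|+\|e^{\delta(R-|s|)}(\eta-\eta^0)\|_{W^{1,4}}$$
on the source and the correspondingly weighted $L^4$ norm on the target.

By (F1), the preglued map $u_R$ has $\|F_R(u_R)\|=O(e^{-\delta R})$. The derivative $dF_R$ is Lipschitz near $u_R$, uniformly in $R$. Indeed, in each product on the neck, one factor is bounded in $C^0$ and the other in the weighted norm.

We claim that $D_R=dF_R(u_R)$ is uniformly invertible. Otherwise there are unit vectors $\eta_R$ with $D_R\eta_R\to0$. A subsequence converges weakly on the two pieces, and $\eta_R^0$ converges to their common asymptotic constant. The limit lies in $\ker D_\infty$, so it vanishes. Elliptic estimates then show that $\eta_R\to0$ off the neck and on bounded parts of it, and also $\eta_R^0\to0$.

On the rest of the neck, $D_R$ is arbitrarily close to $\partial_s+A$. This operator controls the weighted norm of $\eta_R-\eta_R^0$ uniformly, up to terms near the boundary. On $(\ker A)^\perp$ this follows from the spectral gap, since $\delta$ is small. On $\ker A$ it follows by integrating from $s=0$, which in the weighted norm is convolution with $e^{-\delta|s|}$. Hence $\|\eta_R\|\to0$, a contradiction.

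The inverse function theorem gives a unique solution in a ball of fixed radius about $u_R$, at distance tending to zero. It is regular, so it depends smoothly on $R$. Conversely, solutions converging to $\zeta$ satisfy (F1) on the neck with exponent $2\delta$. Their weighted distance from $u_R$ therefore tends to zero, so they eventually lie on this arc. ∎

The linearizations along the arc are uniformly close to the invertible operators $D_R$. Its boundary orientation is therefore the one given by linear gluing.

## 7. Virtual counts

Give a labelled solution the weight
$$w(\xi,l)=\frac{(N-|\mathcal P(\xi)|)!}{N!}.$$
For a problem with $d=0$, let $n_N(\mathbf e)$ be the signed sum of these weights. Define
$$\#\mathsf M=\mathbb E\,n_N\in\mathbb Q .$$

Let $f_a(e_1,\dots,e_a)$ be the signed number of solutions with exactly $a$ probes, labelled bijectively by $1,\dots,a$. Summing over the possible sets of labels gives
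$$\#\mathsf M=\sum_a\frac{\mathbb Ef_a}{a!}.$$
So the count is independent of large $N$.

Consider pairs of solutions of two zero-dimensional problems, labelled injectively as a whole. Their weighted count is
$$\sum_{a,a'}\frac{(N-a-a')!}{N!}\sum_{A,A'}f_a(\mathbf e_A)\,f'_{a'}(\mathbf e_{A'}),$$
where $A,A'$ are disjoint sets of labels of sizes $a,a'$. There are $N!/(a!\,a'!\,(N-a-a')!)$ such pairs of sets. By Lemma 1, the expectation is
$$\#\mathsf M\cdot\#\mathsf M'. \tag{3}$$

The counts have two further properties.

**(V1)** If $\#\mathsf M\ne0$, the problem has an unperturbed solution, possibly broken. This follows from Lemma 4 by letting $\mathbf e\to0$. By (1), we then have $E\ge-\int\max_Y\mathcal R_K$ on the corresponding surface. By (F2), for fixed $k$ only finitely many such values of $E$ lie below any given bound.

**(V2)** If all unperturbed solutions have codimension zero and are regular, then $\#\mathsf M$ is their signed number. Indeed, each persists uniquely in every branch, and the weights of the branches sum to one.

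From now on, constraints have a separate factor for each marked point. They also split as a product across any nondegenerate neck.

**Proposition 7 (Boundary formula).** *For a problem with $d=1$, the following terms sum to zero, with boundary orientations:*

1. *the counts for the facets of $\Sigma$ and the finite endpoints of $I$;*
2. *the products $\#\mathsf M_1\cdot\#\mathsf M_2/|\operatorname{Aut}y|$, over all breakings at nondegenerate orbits $y$;*
3. *for a zero neck at $\lambda=\infty$, the count of pairs of solutions with an isomorphism between their limits in $IY$.*

*Proof.* Fix a generic $\mathbf e$. Let $\tilde Z$ be the set of unbroken labelled solutions, and let $Z$ be its image in the space of configurations. Each $(\xi,l)\in\tilde Z$ lies on an oriented arc. This arc consists of the nearby solutions of the branch $l$, each labelled by restricting $l$ to its own probes. Different arcs may merge.

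A labelling of a subset $\mathcal P'\subset\mathcal P(\xi)$ has $(N-|\mathcal P'|)!/(N-|\mathcal P(\xi)|)!$ extensions. Therefore, over a neighbourhood of $\xi$,
$$w=\sum_l w(\xi,l)\,\mathbf 1_{\operatorname{arc}(l)}.$$
For a function $f$ on $Z$ supported in this neighbourhood and smooth along arcs, it follows that
$$\int_{\tilde Z}w\,df=\sum_{\partial\tilde Z}\pm\, w f. \tag{4}$$
Bump functions in the Sobolev charts give partitions of unity which are smooth along arcs. So (4) holds for all compactly supported $f$ that are smooth along arcs.

For each of the finitely many broken solutions $\zeta$, let $f_\zeta$ be a function of the neck length near $\zeta$, rising from $0$ to $1$. Extend it by zero. By Lemmas 4 and 6, $f=1-\sum f_\zeta$ has compact support. Equation (4) now says that the weighted boundary points and the weighted broken solutions sum to zero.

Apply $\mathbb E$. Solutions broken at $y$ are pairs of solutions with limits identified with $y$, modulo the free diagonal action of $\operatorname{Aut}y$. Their probes are those of the two pieces. Formula (3) gives the terms in (2). ∎

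Counts extend linearly to chains of constraints. They are unchanged by subdivision, since generically no solution lies on a new face. We may thus use cross products of chains.

## 8. Proof of Theorem A

**Complexes and operations.** Represent the Poincaré dual of $\mathfrak b$ in $\bar IY$ by an even cycle $b$ with coefficients in $\Lambda_{>0}$. In every operation, constrain all marked points by $b$ and form the sum
$$\sum_{k,E}\frac{T^E}{k!}\,\#\mathsf M_{k,E}. \tag{5}$$
It converges by (V1), because $b$ has positive valuation. If the output is a nondegenerate orbit $y$, divide by $|\operatorname{Aut}y|$.

A count with a bad orbit at an end vanishes. Indeed, changing the identification with that orbit by an orientation-reversing automorphism reverses all signs.

Let $CF(\mathbf H)$ be spanned over $\Lambda$ by the orientation lines of the good orbits, and define $\partial$ by counting cylinders. Proposition 7 gives $\partial^2=0$. The face terms cancel because $b$ is a cycle, and the factorials in (5) account for the distribution of marked points between the pieces.

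For a zero datum, put
$$HF(\mathbf 0)=H_*(Q;\Lambda)\cong H^*(Q;\Lambda),\qquad Q=IY.$$
Choose rational cycles with $[\Delta_*z_Q]=\sum_i[a_i^\vee\times a_i]$, where $\Delta$ is the diagonal. At a zero input we insert a cycle. At a zero output we insert $a_i^\vee$, multiply by $[a_i]$, and sum over $i$.

By Proposition 7, a surface with $r$ inputs defines a map
$$\mu_r:HF(\mathbf H_1)\otimes\dots\otimes HF(\mathbf H_r)\to HF(\mathbf H_0).$$
It is independent of the cycles representing the classes at zero ends. Applying the proposition to families over $[0,1]$ shows that it is independent of the surface and its system. It is also independent of the data on zero ends, since these may vary in a family.

**Composition.** We claim that inserting the output of $\mu_r$ into an input of $\mu_{r'}$ gives $\mu_{r+r'-1}$. For a nondegenerate neck, this is Proposition 7 for a gluing family.

For a zero neck, the proposition gives the count of matched pairs. This equals the count for the disjoint union with constraint $\Delta_*z_Q$. To see this, note that a solution with that constraint is a matched pair together with a preimage of its matching point in $z_Q$. Generic transversality says that these preimages are regular and avoid faces. Their weighted signed number is the local degree of $z_Q$, which is one.

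By Proposition 7 we may replace $\Delta_*z_Q$ by the homologous cycle $\sum a_i^\vee\times a_i$. Formula (3) then proves the claim.

**Continuation maps are isomorphisms.** Write $\kappa_{\mathbf H'\mathbf H}=\mu_1$. By the composition law, $\kappa_{\mathbf H\mathbf H}$ is idempotent. We show that it is invertible, and hence is the identity.

Compute it with $K=H_t\,dt$ and constant $J$. By (V1), all terms have positive valuation except the term with $k=0$ and $E=0$. It suffices to show that this term is the identity. Its unperturbed solutions are stationary cylinders, and their linearized operators are surjective.

If $H$ is nondegenerate, the stationary cylinder at a good orbit $x$ has $|\operatorname{Aut}x|$ inequivalent pairs of identifications at its ends. All have positive sign. By (V2), the resulting coefficient is $1$.

If $H=0$, the counts with $k=E=0$ form a cocycle on $Q\times Q$, by Proposition 7. It vanishes on simplices missing the diagonal, by (V1). Let $Q'$ be a component of $Q$, of dimension $m$. On $Q'\times Q'$ the cocycle has degree $m$. Duality for the rational homology manifold $|Q'|^2$ gives
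$$H_m(|Q'|^2,|Q'|^2\setminus\Delta;\mathbb Q)\cong\mathbb Q.$$
This group is generated by a small simplex transverse to the diagonal at a generic point. On that simplex, (V2) identifies the count with the intersection number with the diagonal. The cocycle is therefore Poincaré dual to the diagonal, and the corresponding operator is the identity.

It follows that $\kappa_{\mathbf H\mathbf H'}$ and $\kappa_{\mathbf H'\mathbf H}$ are mutually inverse. Between two zero data, $\kappa$ is the identity, because it does not depend on those data.

Put $\mathrm{PSS}=\kappa_{\mathbf H\mathbf 0}$, and use $\mu_2$ for all products. The composition law gives associativity, the unit $\mu_0$, and compatibility with PSS. A family exchanging the two inputs gives supercommutativity.

When all three ends are zero, take $K=0$ and constant $J$. The unperturbed configurations are then exactly the genus zero orbifold stable maps with $3+k$ marked points. The principal component is the one separating the three distinguished points. This defines $*_{\mathfrak b}$.

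**Independence of the bulk cycle.** Let $b_t=b+t\,\partial\beta$, where $\beta$ has coefficients in $\Lambda_{>0}$. Let $h_t$ count cylinders with one point constrained by $\beta$ and the others by $b_t$. With the appropriate overall sign for $h_t$, Proposition 7 gives
$$\dot\partial_t=h_t\partial_t-\partial_th_t .$$
The operator $h_t$ has positive valuation, and its Novikov coefficients are polynomials in $t$. So $\dot U_t=h_tU_t$, $U_0=1$, has a unique solution, and $U_t-1$ has positive valuation. It satisfies $\partial_tU_t=U_t\partial_0$.

Apply the same boundary formula to a surface with one $\beta$-point. It shows that the derivative of its operation, after conjugation by $U_t$ at the nondegenerate ends, is null-homotopic. Integrating in $t$ shows that $U_1$ intertwines all operations, including PSS. At zero ends the identification is the identity.

**Independence of $L$.** Given two functionals $L,L'$, use the perturbation space $\mathcal E\times\mathcal E$ with their iterated functional. Let each type use one of the two factors. Every proof above applies. Systems using only one factor give the two original theories, and the continuation maps compare them.

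All these identifications commute with PSS, so they are canonical. This proves Theorem A. The Corollary follows by comparing dimensions. ∎

## 9. Proof of Theorem B

**Density of nondegenerate Hamiltonians.** We adapt Wasserman's induction on isotropy strata [W]. Hamiltonian flows preserve these strata, whose coarse spaces are symplectic manifolds.

Suppose all orbits in deeper strata are nondegenerate. The fixed points in the next stratum then form a compact set. A small perturbation supported away from the deeper strata makes them nondegenerate within the stratum, and hence finite in number.

Near each one, an invariant quadratic Hamiltonian multiplies every normal return map $P$ by $e^{\epsilon J}$. The crossing forms of this path are definite, so $\det(Pe^{\epsilon J}-1)\ne0$ for small $\epsilon\ne0$. This completes the induction. Thus $H\#F$ is nondegenerate for arbitrarily small $F$, which we may take to vanish near $t=0$.

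**Definition, and properties (1), (2), (6).** On $CF(\mathbf H)$ put
$$\ell\Big(\sum a_xx\Big)=\max_x\,(-\operatorname{val}a_x).$$
Use the same formula on $HF(\mathbf 0)$ with a rational basis. For admissible $H$ define
$$c^{\mathfrak b}(a,H)=\inf\{\ell(z):[z]=\mathrm{PSS}(a)\}.$$

Take $K=((1-f(s))H+f(s)H')\,dt$, where $f$ increases from $0$ to $1$. By (V1), the continuation map raises $\ell$ by at most $\int\max(H'_t-H_t)\,dt$.

This proves (2) for admissible Hamiltonians. It also proves independence of the Floer datum, while the isometry $U_1$ gives independence of the bulk cycle. Comparison with $H=0$ gives finiteness and (1). Extend $c^{\mathfrak b}$ by continuity. Transporting all data by $\psi$ proves (6).

**Property (3).** Let $H$ be nondegenerate. The orbits admitting caps span a direct summand containing the PSS cycles. Choose caps, and put $\hat x=T^{-\mathcal A(x,w)}x$. The energy of a cylinder is the difference of the actions of compatible caps. In the basis $\hat x$, the differential and the PSS cycle are therefore defined over the subfield $\Lambda_\Pi$ with exponents in $\Pi$.

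We use a finite-dimensional form of Usher's best approximation argument [U]. Perform Gaussian elimination on the boundaries, always pivoting on a coordinate where $\ell$ is attained. This gives a basis $v_i$ defined over $\Lambda_\Pi$, with pivots $\hat x_i$. The value $\ell(v_i)$ is attained at $\hat x_i$, and $v_i$ has no $\hat x_j$-component for $j\ne i$.

Subtract a combination of the $v_i$ from the PSS cycle to obtain a cycle $z$ with no pivot components. For any nonzero boundary $v$, the value $\ell(v)$ is attained at a pivot. Hence $\ell(z+v)\ge\ell(v)$, and the ultrametric inequality gives $\ell(z+v)\ge\ell(z)$. Thus
$$c^{\mathfrak b}(a,H)=\ell(z)\in\operatorname{Spec}_\Pi(H).$$

If $\Pi$ is discrete, approximate a general $H$ smoothly by nondegenerate Hamiltonians. The carrying orbits subconverge, and their actions converge in $\mathbb R/\Pi$. This proves (3).

**Property (4).** Let $H^s$ be a smooth family of mean-normalized Hamiltonians with the same time-one map. The function
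$$G_s=\int_0^1(\partial_sH^s_t)\circ\varphi^t_{H^s}\,dt$$
generates the variation of that map. It is therefore constant, and it has mean zero, so $G_s=0$.

The derivative of the action of a transported capped orbit is $G_s(x(0))$. Hence the spectrum is independent of $s$. Choose $\Pi$ countable. In the nondegenerate case, $c^{\mathfrak b}(a,H^s)$ is continuous and takes values in a countable set, so it is constant. In general, apply this to $H^s\#F$ for a small mean-normalized $F$ as above, and let $F\to0$.

**Property (5).** By (2) and (4), we may reparametrize time. This also gives the usual meaning to $H\#H'$ when it is not periodic. So assume that $H'$ is supported in $0<t<\frac12$ and $H$ in $\frac12<t<1$. Then $H\#H'=H+H'$.

In a pair of pants choose two disjoint strips, standard on the ends, joining these time intervals at the respective inputs to the same intervals at the output. Put $K=H'_t\,dt$ on one strip, $K=H_t\,dt$ on the other, and $K=0$ elsewhere. Its curvature is zero.

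Perturb the three Hamiltonians on the ends to make them nondegenerate. The resulting curvature integral is arbitrarily small. By (V1), the product satisfies
$$\ell(\mu_2(z,z'))\le\ell(z)+\ell(z')+\epsilon.$$
Compatibility with PSS and continuity now give (5). ∎
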